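\documentclass[12pt, reqno, a4paper]{amsart}

\usepackage{amssymb}
\usepackage[bookmarks=false]{hyperref}

\theoremstyle{plain}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\theoremstyle{definition}
\newtheorem{example}{Example}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\CC}{\mathbb C}

\begin{document}

\title[Factorial growth of codimensions]{Factorial growth of codimensions of
Lie algebras and their representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Lie algebra, representation, polynomial identity, codimension,
overexponential growth, symmetric group}

\subjclass[2010]{Primary 17B01; Secondary 16R10, 17B10, 20C30.}

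\begin{abstract}
We prove that the codimensions of an arbitrary Lie algebra, or of an arbitrary
representation of a Lie algebra, over a field of characteristic $0$ are either
exponentially bounded or equal to $(n!)^{1-1/q+o(1)}$ where $q\geqslant 2$ is an
integer or $q=\infty$. This is the analog of Amitsur's conjecture for
overexponential growth.
\end{abstract}

\maketitle

\section{Introduction}

By A.~Regev's theorem~\cite{Regev}, the codimensions of an associative PI-algebra
are exponentially bounded. S.A.~Amitsur conjectured that the base of the exponent
is an integer. This was confirmed by A.~Giambruno and
M.V.~Zaicev~\cite[Theorem~6.5.2]{ZaiGia}. The same is true for finite dimensional
Lie algebras (M.V.~Zaicev~\cite{ZaiLie}) and for finite dimensional
representations of Lie algebras (A.S.~Gordienko~\cite{Gordienko}).

For infinite dimensional Lie algebras both statements fail. The exponent can be
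fractional~\cite{ZaiMish}, and the codimensions of I.B.~Volichenko's
variety~\cite{Volichenko} grow like $\sqrt{n!}$. V.M.~Petrogradsky~\cite{Pet97, Pet21}
introduced a scale for overexponential growth. Its first level consists of the
functions $(n!)^{1-1/q}$ with a real parameter $q\geqslant 1$. He also found the
growth of all polynilpotent varieties, and there the parameter is an integer.
For general Lie PI-algebras, upper bounds close to $n!$ are due to A.N.~Grishkov,
Yu.P.~Razmyslov~\cite{Razmyslov}, and V.M.~Petrogradsky; see~\cite{Pet21}. Thus
Amitsur's question takes the following form: does the parameter $q$ always exist,
and is it always an integer? We give a positive answer with no assumptions on the
algebra or the representation.

Let $F$ be a field of characteristic $0$ and let
$\rho\colon L\to\mathfrak{gl}(V)$ be a representation of a Lie $F$-algebra $L$.
Here $L$ and $V$ may have any dimension. An associative polynomial
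$f(x_1,\ldots,x_n)$ is a \textit{polynomial identity} of $\rho$ if
$f(\rho(a_1),\ldots,\rho(a_n))=0$ for all $a_i\in L$. The $n$th
\textit{codimension} $c_n(\rho)$ is the dimension of the space of multilinear
polynomials in $x_1,\ldots,x_n$ modulo these identities. The codimensions $c_n(L)$
are defined in the same way using Lie polynomials and the ideal $\Id(L)$ of
identities of $L$.

\begin{theorem}\label{TheoremMain}
Let $c_n$ be the codimensions of a Lie algebra, or of a representation of a Lie
algebra, over a field of characteristic $0$. Then exactly one of the following holds:
\begin{enumerate}
\item there exists $K>0$ such that $c_n\leqslant K^n$ for all $n\in\mathbb N$;
\item $c_n=(n!)^{1-1/q+o(1)}$ for some integer $q\geqslant 2$;
\item $c_n=(n!)^{1-o(1)}$.
\end{enumerate}
Moreover, there exist absolute constants $C$ and $n_0$ such that in Cases 2 and~3
$$c_n\geqslant (n!)^{1-1/q}(\ln n)^{-Cn}\quad\text{for all } n\geqslant n_0,$$
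where $1/q=0$ in Case 3.
\end{theorem}

\begin{corollary}
If $c_n<\sqrt{n!}\,(\ln n)^{-Cn}$ for a single $n\geqslant n_0$, then the
codimensions are exponentially bounded. In particular, exponential boundedness of
the codimensions always follows from finitely many identities.
\end{corollary}

For the second assertion it suffices to take a basis of the multilinear identities
of one large degree. All cases of the theorem occur; see
Section~\ref{SectionExamples}. B.~Gunby and D.~P\'alv\"olgyi~\cite{GunPal} obtained
a similar list of growth rates for pattern classes of set partitions. We do not
use their result.

The proof needs no structure theory. We show that a multilinear component is
generated by monomials whose letters are grouped in small bundles, and that any
collection of bundles lies in a monomial of only slightly larger degree. Sampling
the bundles lets us compare codimensions in very different degrees. This yields
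the existence of $q$ (Section~\ref{SectionUpper}). Its integrality is proved by
elimination of variables (Section~\ref{SectionIntegrality}). Finally, $q=1$ implies
an exponential bound (Section~\ref{SectionExponential}).

\medskip

It is sufficient to consider Lie algebras. Indeed, put $\hat L=V\rtimes\rho(L)$
where $V$ is an abelian ideal. A multilinear Lie polynomial vanishes on $\hat L$ if
and only if it vanishes on $\rho(L)$ and under all substitutions with exactly one
variable in $V$. Since
$c_{n+1}(\rho(L))\leqslant c_{n+1}(\rho)\leqslant (n+1)c_n(\rho)$, we get
\begin{equation}\label{EqRep}
c_n(\rho)\leqslant c_{n+1}(\hat L)\leqslant 2(n+1)c_n(\rho).
\end{equation}
The multilinear identities of $L$ are defined over a countable subfield of $F$, and
an extension of scalars preserves codimensions. Hence we may take $F=\CC$.

From now on $c_n=c_n(L)$. Nilpotent algebras belong to Case 1, so we assume that
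$c_n\geqslant 1$ for all $n$. Define $\beta_n\in[0,1]$, $n\geqslant 2$, by
$$n!/c_n=n^{\beta_n n}.$$
The sequence $n!/c_n$ is non-decreasing because $c_{n+1}\leqslant (n+1)c_n$.

Let $\cL$ be the free Lie algebra on a countable set of \textit{letters}, let
$\cL^{(0)}=\cL\supseteq\cL^{(1)}\supseteq\ldots$ be its derived series, and let
$\gamma_k$ denote the terms of a lower central series. Long commutators are
left-normed. A \textit{monomial} is a multilinear commutator with any bracketing.
For a finite set of letters $N$ and a subspace $B\subseteq\cL$, let $B(N)$ be the
space of elements of $B$ multilinear in $N$. Put
$$W(N)=\cL(N)/(\cL(N)\cap\Id(L)).$$
This is a module of dimension $c_{|N|}$ over the symmetric group $\Sym(N)$.

Let $Y\subsetneqq N$. A \textit{$Y$-substitution} $\theta$ replaces every letter
$x\in N\setminus Y$ with a commutator $[x,y_1,\ldots,y_k]$, $k\geqslant 0$, so that
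each letter of $Y$ is used exactly once. We say that $y_1,\ldots,y_k$ are
\textit{attached} to $x$. Such $\theta$ induces a map $W(N\setminus Y)\to W(N)$.

We begin with four lemmas on the free Lie algebra. The first one is a form of
Lazard elimination.

\begin{lemma}\label{LemmaLazard}
Let $v$ be a left-normed monomial in $N$ whose first letter is not in $Y$, and let
$v'$ be obtained from $v$ by deleting the letters of $Y$. Then
$v=\sum_\theta\theta(v')$ where $\theta$ runs over all ways to attach the letters
of $Y$, in the order of their appearance, to earlier letters of $N\setminus Y$. In
particular, the images of $\cL(N\setminus Y)$ under $Y$-substitutions span $\cL(N)$.
\end{lemma}
\begin{proof}
The formula follows by induction on the degree since $\ad y$ is a derivation.
Left-normed monomials with a fixed first letter span $\cL(N)$.
\end{proof}

\begin{lemma}\label{LemmaCore}
Let $i\geqslant 1$, $h\geqslant 5$, and $n=|N|$. Modulo $\cL^{(i+1)}$, every element
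of $\gamma_{h^2}(\cL^{(i-1)})(N)$ is a linear combination of monomials
$[c,v_1,\ldots,v_k]$ where $c\in\cL^{(i)}$ and $\deg c\leqslant 4n/h$.
\end{lemma}
\begin{proof}
Consider $[b_1,\ldots,b_{h^2}]$ where $b_j\in\cL^{(i-1)}$ are monomials. Choose $h$
of the $b_j$ with the smallest degrees. Their total degree is at most $n/h$. Regard
them as new letters and apply Lemma~\ref{LemmaLazard} to the set of all other
letters. We obtain a linear combination of elements
\begin{equation}\label{EqCore}
[t_1,\ldots,t_h,y_1,\ldots,y_s],\qquad s\geqslant 0,
\end{equation}
where $y_j$ are letters and each $t_j$ is one of the chosen monomials with $e_j$
letters attached. If $e_1+e_2\leqslant 2n/h+1$, then $c=[t_1,t_2]$ has degree at most
$3n/h+1\leqslant 4n/h$, as required. Suppose $e_1+e_2>2n/h+1$. We express the element
through elements~(\ref{EqCore}) with smaller $e_1+e_2$.

We have $[[b,y],b']=[b,b',y]-[b,[b',y]]$. In the term coming from $[b,b',y]$, the same
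identity moves $y$ to the right, so that $y$ gets attached to one of $t_3,\ldots,t_h$
or stands after $t_h$. Hence, modulo elements with smaller $e_1+e_2$, attached letters
can be transferred between $t_1$ and $t_2$. So we may assume $|e_1-e_2|\leqslant 1$.
Then $e_1,e_2>n/h$, and therefore $e_j\leqslant n/h$ for some $j\geqslant 3$. The
factors $t_3,\ldots,t_h$ can be permuted modulo $\cL^{(i+1)}$, so let $j=3$. Now
$$[t_1,t_2,t_3]=[t_1,t_3,t_2]-[t_2,t_3,t_1],$$
and $e_1+e_2$ is smaller in both terms on the right.
\end{proof}

Fix $h\geqslant 5$. A \textit{tree} of height $0$ is a letter. A tree of height at
most $i\geqslant 1$ is a letter or a monomial $u$ written in one of two forms:
\begin{itemize}
\item (\textit{thin}) $u=[u_1,\ldots,u_k]$ where $2\leqslant k<h^2$;
\item (\textit{fat}) $u=[c,u_1,\ldots,u_k]$ where the \textit{core} $c$ is any
monomial with $\deg c\leqslant (4/h)\deg u$.
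\end{itemize}
In both cases the \textit{children} $u_j$ are trees of height at most $i-1$. The
\textit{nodes} of $u$ are $u$ itself and the nodes of its children. A
\textit{rearrangement} of $u$ is obtained by permuting the children in any number of
fat nodes.

\begin{lemma}\label{LemmaTree}
Let $U\subsetneqq\cL(N)$ be a $\Sym(N)$-submodule. Then there exists a tree
$u\in\cL(N)\setminus U$ of height at most $\log_2|N|$ such that all rearrangements
of $u$ are congruent to $u$ modulo $U$.
\end{lemma}
\begin{proof}
Let $i$ be the largest number with $\cL^{(i)}(N)\not\subseteq U$. Then
$2^i\leqslant|N|$. By induction on $i$ we find such a tree of height at most $i$ in
$\cL^{(i)}(N)$. If $i=0$, then $|N|=1$. Let $i\geqslant 1$ and $B=\cL^{(i-1)}$.

Suppose $\gamma_{h^2}(B)(N)\subseteq U$. Take the largest $k$ with
$\gamma_k(B)(N)\not\subseteq U$, so $2\leqslant k<h^2$. For some partition
$N=N_1\sqcup\ldots\sqcup N_k$ the map
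$\Phi(v_1,\ldots,v_k)=[v_1,\ldots,v_k]+U$ is nonzero on $\prod B(N_j)$.

Suppose $\gamma_{h^2}(B)(N)\not\subseteq U$. By Lemma~\ref{LemmaCore}, some
$[c,v_1,\ldots,v_k]$ with $c\in\cL^{(i)}$, $\deg c\leqslant 4|N|/h$, is not in $U$.
Fix $c$ and take $k$ minimal. Let $N_j$ be the set of letters of $v_j$, and define
$\Phi(v_1,\ldots,v_k)=[c,v_1,\ldots,v_k]+U$ on $\prod\cL(N_j)$. By the Jacobi identity
and the minimality of $k$, this coset does not depend on the order of the factors
$v_j$.

In both cases $\Phi$ vanishes if one of the arguments lies in $\cL^{(i)}$. We choose
$u_1,\ldots,u_k$ successively. Let $U_j$ be the set of all $v$ in the $j$th factor of
the domain such that $\Phi(u_1,\ldots,u_{j-1},v,\cdot,\ldots,\cdot)$ is the zero map.
It is a proper $\Sym(N_j)$-submodule of this factor and contains $\cL^{(i)}(N_j)$. The
inductive assumption gives a tree $u_j\notin U_j$ of height at most $i-1$ in this
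factor whose rearrangements are congruent to it modulo $U_j$. Then
$\Phi(u_1,\ldots,u_k)\ne0$. This value does not change if we rearrange first $u_k$,
then $u_{k-1}$, and so on. Thus the corresponding monomial is the required tree.
\end{proof}

Starting from any submodule $U_0$ and applying Lemma~\ref{LemmaTree} repeatedly, we
obtain a chain
\begin{equation}\label{EqChain}
U_0\subsetneqq U_1\subsetneqq\ldots\subsetneqq U_s=\cL(N),\qquad s\leqslant 4^{|N|},
\end{equation}
in which $U_j/U_{j-1}$ is generated by the tree chosen for $U_{j-1}$. The bound on $s$
holds because these trees have pairwise different bracketings.

Now let $n=|N|$ be large. Put $\ell=\lceil\log_2 n\rceil$ and $h=\ell^2$, and let $u$ be
a tree in $N$ of height at most $\ell$. Call a node \textit{big} if its degree is at
least $\ell^{12}$ and \textit{short} if its degree is less than $\ell^6$. A child of a
big node that is neither big nor short is a \textit{bundle of type I}. The short
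children of each big fat node are divided into \textit{bundles of type II}, each of
total degree between $\ell^6$ and $2\ell^6$, with fewer than $\ell^6$ letters left over.
We identify a bundle with its set of letters.

\begin{lemma}\label{LemmaBundles}
\textup{(a)} The bundles are disjoint, each has between $\ell^6$ and $\ell^{12}$
letters, and they cover all but at most $5n/\ell$ letters.

\textup{(b)} Given $R\geqslant1$ bundles, some rearrangement of $u$ is a monomial in
their letters and in at most $R\ell^5$ further monomials, called
\textup{connectors}. If no two of them are bundles of type II at the same node, then
each of them, together with at most one connector, forms a submonomial.

\textup{(c)} Given a nonempty set of short children of one big fat node, some
rearrangement of $u$ is a monomial in these children and at most $\ell^5$ connectors.
\end{lemma}
\begin{proof}
At a big fat node $v$ we lose the core and fewer than $\ell^6$ other letters. At a big
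thin node $v$ we lose fewer than $\ell^{10}$ letters. In both cases the loss is at most
$5\deg v/\ell^2$. Nodes of equal depth are disjoint, which gives (a).

At most $R\ell$ big nodes contain letters of the chosen bundles. At each such fat node,
put first the children that contain no chosen letters, then the members of the chosen
bundles of type II, and then the other children. The core and the first group form a
single connector. Each such thin node gives fewer than $h^2=\ell^4$ connectors. This
proves (b), and (c) is proved in the same way.
\end{proof}

\section{Upper bound}\label{SectionUpper}

For a nonzero vector $u$ of a $\Sym(N)$-module and a subset $S\subseteq N$, put
$$\Gamma(S)=\frac{|S|!}{\dim\CC\Sym(S)u}\geqslant 1.$$
If $S_1,S_2\subseteq S$ are disjoint, then the annihilator of $u$ in $\CC\Sym(S_1)$
annihilates $\CC\Sym(S_2)u$. Passing to cosets of $\Sym(S_1)\times\Sym(S_2)$, we obtain
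\begin{equation}\label{EqSuper}
\Gamma(S)\geqslant\Gamma(S_1)\Gamma(S_2).
\end{equation}

For a finite group $H$ we regard $\CC H$ as an algebra of operators on the regular
representation. Let $\tau(a)$ be the coefficient of $1$ in $a\in\CC H$. The annihilator
of a vector $v$ in a $\CC H$-module is $\CC H(1-X)$ for a self-adjoint idempotent $X$.
We call $X$ the \textit{support} of $v$. Note that $Xv=v$ and
$\dim\CC Hv=|H|\tau(X)$.

The next lemma is in the spirit of the chain rules for entropy used in quantum
information theory.

\begin{lemma}\label{LemmaPeel}
Let $\{1\}=H_0\subseteq H_1\subseteq\ldots\subseteq H_s=H$ be finite groups and let $v$
be a unit vector in a unitary representation of $H$. Suppose
$\dim\CC Hv<|H|\gamma^{-s}$ where $\gamma\geqslant1$. For each $j$ let
$Z_j\subseteq H_j/H_{j-1}$ be a set of at most $\gamma/(4s^4)$ cosets. Then there exist
$j$, $\sigma\in H_j$, and $a\in\CC H_{j-1}$ such that $\sigma H_{j-1}\notin Z_j$,
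$\|a\|\leqslant1$, and
$$|\langle\sigma av,v\rangle|\geqslant\frac1{2s^2[H_j:H_{j-1}]}.$$
\end{lemma}
\begin{proof}
Let $\mathsf E_j\colon\CC H\to\CC H_j$ delete the terms outside $H_j$. This is a positive
map of $\CC H_j$-bimodules that preserves $\tau$. Let $X_s$ be the support of $v$, and
let $X_{j-1}\in\CC H_{j-1}$ be the spectral projection of $\mathsf E_{j-1}(X_j)$ for the
interval $[1/\gamma,\infty)$. Then $\tau(X_{j-1})\leqslant\gamma\tau(X_j)$. Hence
$\tau(X_0)<1$, i.e. $X_0=0$. Since
$$\|X_jv\|\leqslant\|X_{j-1}v\|+\|X_j(1-X_{j-1})v\|$$
and $\|X_sv\|=1$, for some $j$ the element $A=(1-X_{j-1})X_j(1-X_{j-1})$ satisfies
$\langle Av,v\rangle\geqslant s^{-2}$.

Write $A=\sum_\sigma\sigma a_\sigma$ where $\sigma$ runs over representatives of
$H_j/H_{j-1}$ and $a_\sigma\in\CC H_{j-1}$. As $0\leqslant A\leqslant1$,
$$\sum_\sigma a_\sigma^*a_\sigma=\mathsf E_{j-1}(A^2)\leqslant\mathsf E_{j-1}(A)
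\leqslant1/\gamma.$$
Thus $\|a_\sigma\|\leqslant1$. By the Cauchy--Schwarz inequality, the cosets from $Z_j$
contribute at most $\sqrt{|Z_j|/\gamma}\leqslant1/(2s^2)$ to $\langle Av,v\rangle$. One of
the remaining cosets has the required property.
\end{proof}

Let $m$ and $n=|N|$ be large integers with
\begin{equation}\label{EqRange}
(\ln n)^{1/4}\leqslant\ln m\leqslant2(\ln n)^{1/2},
\end{equation}
and put $\varepsilon(m)=\ln\ln m/\ln m$. In this section all implied constants are
absolute.

\begin{lemma}\label{LemmaSample}
Let $u$ be a nonzero vector of a $\Sym(N)$-module. Let $\cP$ be a family of disjoint
subsets of $N$ with sizes between $\ell^6$ and $\ell^{12}$. Colour its members so that
each colour is used at most $n/m^4$ times. Let $b\leqslant1$, and suppose that
$\Gamma(S)>R^{bRd}$ whenever $S$ is a union of $R=\lceil m/d\rceil$ members of the same
size $d$ and of distinct colours. Then for the union $S_0$ of all members we have
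$$\ln\Gamma(S_0)\geqslant\bigl(b|S_0|-O(\varepsilon(m)n)\bigr)\ln n.$$
\end{lemma}
\begin{proof}
Write $\varepsilon=\varepsilon(m)$ and fix $d$. By~(\ref{EqRange}),
$$p=\lfloor bd-5-2d\ln d/\ln R\rfloor=(b-O(\varepsilon))d .$$
If $p\leqslant0$, then $b\leqslant O(\varepsilon)$ and there is nothing to prove. Let
$\cQ\subseteq\cP$ consist of $M\geqslant n/m^2$ members of size $d$, and let $S$ be their
union. We claim that for some $P\in\cQ$
\begin{equation}\label{EqStep}
\Gamma(S)/\Gamma(S\setminus P)\geqslant M^p(Rd)^{-4d}.
\end{equation}

Let $H=\Sym(S)$ and let $X\in\CC H$ be the support of $u$. Identify $E=\CC Hu$ with
$\CC HX$, and $u$ with $X$. Equip $E$ with the invariant inner product
$\langle a,a'\rangle=\tau(a'^*a)/\tau(X)$. Then $\|u\|=1$ and
$$\sum_{\sigma\in H}|\langle\sigma u,w\rangle|^2=\Gamma(S)\|w\|^2
\quad\text{for all } w\in E.$$
For $P\in\cQ$ put $H_P=\Sym(S\setminus P)$ and $E_P=\CC H_Pu$. Summing over an orthonormal
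basis of $E_P$, we get
\begin{equation}\label{EqFrame}
\frac{\Gamma(S)}{\Gamma(S\setminus P)}=\sum_{\sigma H_P\in H/H_P}\|\pr_{\sigma E_P}u\|^2,
\end{equation}
where $\pr$ is the orthogonal projection. The cosets $\sigma H_P$ correspond to the
restrictions $\sigma|_P$.

At least $M^R/2$ tuples $(P_1,\ldots,P_R)\in\cQ^R$ have distinct colours. For each of them
apply Lemma~\ref{LemmaPeel} to $H_j=\Sym(P_1\cup\ldots\cup P_j)$ with $\gamma=R^{bd}$. Let
$Z_j$ consist of the cosets for which $\sigma(P_j)$ meets at most $p$ of the sets $P_i$.
Then $|Z_j|\leqslant R^p(pd)^d\leqslant\gamma/(4R^4)$. We obtain $P=P_j$ and $\sigma$ such
that $\sigma(P)$ meets at least $p+1$ members of the tuple and
$$\|\pr_{\sigma E_P}u\|\geqslant|\langle\sigma au,u\rangle|\geqslant\frac1{2R^2(Rd)^d}.$$
A given pair $(P,\sigma|_P)$ arises from at most $R^{p+1}M^{R-p-1}$ tuples. Hence some $P$
occurs with at least $M^p/(2R^{p+1})$ different restrictions $\sigma|_P$.
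Now~(\ref{EqFrame}) implies~(\ref{EqStep}).

By~(\ref{EqRange}), the right hand side of~(\ref{EqStep}) is at least
$n^{(b-O(\varepsilon))d}$. Remove members of size $d$ one by one until fewer than $n/m^2$
remain. Doing this for every $d$, we leave at most $\ell^{24}n/m^2=O(\varepsilon n)$
letters. It remains to apply~(\ref{EqSuper}).
\end{proof}

Consider the chain~(\ref{EqChain}) with $U_0=\cL(N)\cap\Id(L)$. One of its factors has
dimension at least $4^{-n}c_n$. We call the tree $u$ that generates this factor
\textit{dominant}. For its image in the factor we have
\begin{equation}\label{EqDominant}
\Gamma(N)\leqslant4^nn^{\beta_nn}.
\end{equation}

\begin{theorem}\label{TheoremLimit}
The limit $\beta=\lim\limits_{n\to\infty}\beta_n$ exists. There are absolute constants
$C_0$ and $m_0$ such that $\beta_m\leqslant\beta+C_0\varepsilon(m)$ for all $m\geqslant m_0$.
\end{theorem}
\begin{proof}
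Suppose that~(\ref{EqRange}) holds, and let $u$ be a dominant tree of degree $n$. Let $S$
be a union of $R=\lceil m/d\rceil$ bundles of size $d$. By Lemmas~\ref{LemmaTree}
and~\ref{LemmaBundles}, the image of $u$ is a value of a monomial of degree $m'$ in which
the letters of $S$ are separate variables, and
$m\leqslant|S|\leqslant m'\leqslant(1+1/\ell)|S|$. Therefore
$\dim\CC\Sym(S)u\leqslant c_{m'}$ and
$$\Gamma(S)\geqslant\frac{|S|!}{m'!}\cdot\frac{m!}{c_m}>R^{(\beta_m-O(\varepsilon(m)))Rd}.$$
Apply Lemma~\ref{LemmaSample} to the family of all bundles, each with its own colour.
Together with Lemma~\ref{LemmaBundles}(a) and~(\ref{EqDominant}), this gives
\begin{equation}\label{EqTransfer}
\beta_n\geqslant\beta_m-O(\varepsilon(m)).
\end{equation}

Now fix a large $m$ and take any $n$ with $\ln n\geqslant(\ln m)^2$. As long as
$\ln n>(\ln m)^4$, replace $n$ with $\lceil\exp\sqrt{\ln n}\,\rceil$. Finally pass to $m$.
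Every step satisfies~(\ref{EqRange}). The errors form a sum dominated by a geometric
progression with the largest term $O(\varepsilon(m))$. So~(\ref{EqTransfer}) holds for
all such $n$. Hence $\liminf\beta_n\geqslant\beta_m-O(\varepsilon(m))$, and both assertions
follow.
\end{proof}

\section{Integrality}\label{SectionIntegrality}

In this section we assume, aiming at a contradiction, that
$$\frac1{q+1}<\beta<\frac1q\quad\text{for some } q\in\mathbb N.$$
The left inequality will allow us to eliminate at most $q$ letters at a time while gaining
a factor of almost $n$. By the right inequality, this is more than the average gain.

\begin{lemma}\label{LemmaBlocks}
There exists $0<\delta\leqslant1/q-\beta$ with the following property. Let integers $M$,
$D$, $n$ vary so that
$$M\to\infty,\quad D\geqslant q+1,\quad\ln D=o(\ln M),\quad n=(1+o(1))MD.$$
Let $V\subseteq W(N)$, $|N|=n$, be spanned by the values $f(B_1,\ldots,B_M)$ of multilinear
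Lie polynomials $f$ at monomials $B_i$ of degree at least $D$. Then
$\dim V\leqslant n!\,n^{-(\beta+\delta)n}$ for large $M$.
\end{lemma}
\begin{proof}
Put $\kappa=(q+1)\beta-1\in(0,1)$ and $\ell=\lceil\log_2M\rceil$. Choose an integer $R$ with
$\ln(D\ell)=o(\ln R)$ and $\ln R=o(\ln M)$. All $o$-terms below are uniform in the choices
made during the proof.

Take the chain~(\ref{EqChain}) with $U_0=0$ for polynomials $f$ in $M$ variables. It induces
a filtration of $V$ of length at most $4^M$. Fix one step of the chain. It is given by a
submodule $U$ and a tree $g$ in $M$ variables.

\medskip
\textit{Step 1: norms.} Let $N'\subseteq N$, and let $w\colon N'\to\{1,\ldots,2D\}$ assign
weights to the letters. Denote by $\Omega(N',w)$ the set of $M$-tuples of formal bracketed
words, called \textit{blocks}, such that each letter of $N'$ is used exactly once and each
block has total weight at least $D$. Let $E(N',w)$ be the span of the elements
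$g(\omega)\in W(N')$, $\omega\in\Omega(N',w)$, taken modulo the span of all $f(\omega)$,
$f\in U$. The factor of $V$ under consideration is $E(N,1)$.

The space $E(N',w)$ is a quotient of the Hilbert space with the orthonormal basis
$\Omega(N',w)$. We give it the quotient norm and put $\nu(\omega)=\|g(\omega)\|$. Then
\begin{equation}\label{EqTrace}
\sum_\omega\nu(\omega)^2=\dim E(N',w)\leqslant c_{n'},\qquad n'=|N'|.
\end{equation}
The permutations that preserve weights form a group of order at least $n'!(2D)^{-n'}$. It
acts freely on $\Omega(N',w)$ and unitarily on $E(N',w)$. Hence
\begin{equation}\label{EqCrude}
\nu(\omega)^2\leqslant(2D)^{n'}c_{n'}/n'!.
\end{equation}

For a $Y$-substitution $\theta$, let $w_\theta(x)$ be the total weight of $\theta(x)$. We
consider only those $\theta$ for which $w_\theta\leqslant2D$. Such $\theta$ embeds
$\Omega(N'\setminus Y,w_\theta)$ into $\Omega(N',w)$ and induces a linear map
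$E(N'\setminus Y,w_\theta)\to E(N',w)$. For a fixed $Y$ the images of these embeddings are
disjoint, because $\theta(x)$ is recovered as the maximal subword $[x,y_1,\ldots,y_k]$ with
$y_i\in Y$. The norm of a linear functional $\xi$ on $E(N',w)$ is the Euclidean norm of the
function $\omega\mapsto\xi(g(\omega))$. Therefore, for every $Y$,
\begin{equation}\label{EqDisjoint}
\sum_\theta\|\xi\circ\theta\|^2\leqslant\|\xi\|^2.
\end{equation}

\medskip
\textit{Step 2: one elimination.} Let $\omega\in\Omega(N',w)$ have left-normed blocks. Call a
block \textit{active} if it has weight at most $2D$ and at least $q+1$ letters. The last $q$
letters of an active block are called \textit{outer}. Suppose that at most $\kappa M/100$
blocks are inactive. We shall find $\omega'\in\Omega(N'\setminus Y,w')$,
$1\leqslant|Y|\leqslant q$, with
\begin{equation}\label{EqEliminate}
\nu(\omega)^2\leqslant M^{-1+o(1)}\nu(\omega')^2.
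\end{equation}
The tuple $\omega'$ will be obtained by permuting letters and then deleting $Y$ from one
active block. Its blocks will have the same weights as those of $\omega$.

We may assume $v=g(\omega)\ne0$. Put $\xi=\langle\,\cdot\,,v\rangle$, so that
$\|\xi\|=\nu(\omega)$. The bundles of $g$ are now sets of blocks of $\omega$. Call a bundle
\textit{good} if the proportion of inactive blocks in it is at most $\kappa/4$. By
Lemma~\ref{LemmaBundles}(a), the number $r$ of good bundles is at least $M/(2\ell^{12})$.

Fix $R$ good bundles, and let $A$ be the number of their active blocks. Then
$\frac34R\ell^6\leqslant A\leqslant R\ell^{12}$. Write each of these blocks as
$[z,x_1,\ldots,x_q]$ where $x_i$ are the outer letters. Regard $z$, the inactive blocks, and
the connectors from Lemma~\ref{LemmaBundles}(b) as single variables. Then $v$ is a value of a
monomial of degree at most $(q+1+\kappa/2)A$. Let $H$ be the group of weight-preserving
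permutations of these $qA$ outer letters. Since $|H|\geqslant(qA)!(2D)^{-qA}$ and
$\beta_m\to\beta$,
$$\ln\frac{|H|}{\dim\CC Hv}\geqslant\bigl(q-(1-\beta)(q+1+\kappa/2)-o(1)\bigr)A\ln A
\geqslant\frac\kappa3A\ln A.$$

Put $k=\lceil30/\kappa\rceil$ and divide the $A$ blocks into $s=\lceil A/k\rceil$ groups of at
most $k$ blocks. Let $H_j\subseteq H$ consist of the permutations that move only outer letters
of the first $j$ groups. Let $Z_j$ consist of the cosets that send each outer letter of the
$j$th group into its own bundle. For $\gamma=A^5$ we have
$$\gamma^s<A^{\kappa A/3},\qquad|Z_j|\leqslant(q\ell^{12})^{qk}\leqslant\gamma/(4s^4),\qquad
[H_j:H_{j-1}]=M^{o(1)}.$$
Lemma~\ref{LemmaPeel} gives $j$, $\sigma$, and $a$ such that
$|\xi(\sigma av)|\geqslant M^{-o(1)}\nu(\omega)^2$. Moreover, for some block $B$ of the $j$th
group, $\sigma B$ contains a letter from a chosen bundle $P$ other than the bundle of $B$.

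Let $Y$ be the set of all letters of $\sigma B$ that come from $P$. These letters are outer in
$\sigma B$, so $1\leqslant|Y|\leqslant q$. Delete them from $\sigma\omega$ and denote the
result by $\omega'$. By Lemma~\ref{LemmaLazard}, $\sigma v$ is a sum of at most $(2D)^q$
elements $\theta(g(\omega'))$, where each $\theta$ attaches $Y$ to other letters of $\sigma B$.
The element $a'=\sigma a\sigma^{-1}$ involves only weight-preserving permutations that fix all
letters of $\sigma B$. Thus it commutes with $\theta$ and has norm at most $1$ on
$E(N'\setminus Y,w_\theta)$. Since $\sigma av=\sum_\theta\theta(a'g(\omega'))$, for one of
these $\theta$ we have
\begin{equation}\label{EqLarge}
\|\xi\circ\theta\|\,\nu(\omega')\geqslant M^{-o(1)}\nu(\omega)^2,
\end{equation}
where $\omega'$ carries the weights $w_\theta$.

Now let the set of $R$ good bundles vary. The pair $(Y,\theta)$ determines two distinct members
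of this set: the bundle $P$, and the bundle of a letter to which some element of $Y$ is
attached. Hence we obtain at least $r(r-1)/R^2$ different pairs. Each $Y$ consists of outer
letters of one good bundle, so there are at most $r(q\ell^{12})^q$ possible sets $Y$. Thus one
set $Y$ occurs with at least $M^{1-o(1)}$ substitutions $\theta$. By~(\ref{EqDisjoint}), one of
them satisfies $\|\xi\circ\theta\|^2\leqslant M^{-1+o(1)}\nu(\omega)^2$. Together
with~(\ref{EqLarge}) this proves~(\ref{EqEliminate}).

\medskip
\textit{Step 3: iteration.} Start with $\omega\in\Omega(N,1)$ whose blocks are left-normed. Only
$o(M)$ blocks have weight greater than $2D$. Any other block stays active until it has lost at
least $D-q\geqslant D/(q+1)$ letters. Put $\eta=\kappa/(200(q+1))$. Then Step 2 can be repeated
until the number $e$ of deleted letters first exceeds $\eta n$. This takes at least $e/q$ steps.
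Applying~(\ref{EqCrude}) at the end, we get
$$\nu(\omega)^2\leqslant n^{-e/q-\beta(n-e)+o(n)}\leqslant n^{-(\beta+\eta(1/q-\beta))n+o(n)}.$$
For arbitrary $\omega\in\Omega(N,1)$, the element $g(\omega)$ is a signed sum of at most $2^n$
such elements with left-normed blocks. So the last bound holds for all $\omega$. Since
$|\Omega(N,1)|\leqslant8^nn!$, the lemma follows from~(\ref{EqTrace}) with
$\delta=\eta(1/q-\beta)/2$.
\end{proof}

\begin{theorem}\label{TheoremInteger}
Either $\beta=0$ or $1/\beta\in\mathbb N$.
\end{theorem}
\begin{proof}
Otherwise the assumption of this section holds for some $q$. Take $\delta$ from
Lemma~\ref{LemmaBlocks}. Let $u$ be a dominant tree of large degree $n$, let
$\ell=\lceil\log_2n\rceil$, and put $m=\lceil\exp\sqrt{\ln n}\,\rceil$. Call a node
\textit{heavy} if it carries more than $n/m^4$ bundles of type II. There are at most $m^4$ heavy
nodes.

Let $\cP$ consist of all bundles except the bundles of type II at heavy nodes. Give each bundle
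of type I its own colour, and colour the bundles of type II by their nodes. Let $S$ be a union of
$R=\lceil m/d\rceil$ members of size $d$ with distinct colours. By Lemma~\ref{LemmaBundles}(b),
$u$ is a value of a monomial of degree $(1+o(1))Rd$ that has $R$ disjoint submonomials of degree
at least $d$. Regard these submonomials as letters and apply Lemma~\ref{LemmaLazard} to the
remaining connectors. We see that the monomial lies in the space from Lemma~\ref{LemmaBlocks}
with $M=R$ and $D=d$. This space is invariant under permutations of variables. Hence
$\Gamma(S)>R^{(\beta+\delta-o(1))Rd}$. By Lemma~\ref{LemmaSample}, the union $S_0$ of $\cP$
satisfies
$$\ln\Gamma(S_0)\geqslant\bigl((\beta+\delta)|S_0|-o(n)\bigr)\ln n.$$

Now consider a heavy node and a number $D<\ell^6$. Let $S$ be the set of letters in its children
of degree $D$, and let $M=|S|/D$. The sets $S$ with $|S|\leqslant n/m^6$ contain $o(n)$ letters in
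total, and we discard them. For the other sets $\ln M=(1-o(1))\ln n$. We claim that
$$\ln\Gamma(S)\geqslant(\beta+\delta-o(1))|S|\ln n.$$
If $D\geqslant q+1$, this follows as above from Lemmas~\ref{LemmaBundles}(c), \ref{LemmaLazard},
and~\ref{LemmaBlocks}. Let $D\leqslant q$. Permutations of children with the same bracketing are
permutations of $S$ that fix the image of $u$. Hence $\Gamma(S)\geqslant M!/4^{qM}$, and the claim
follows from $1/D\geqslant1/q\geqslant\beta+\delta$.

The sets considered are disjoint and cover all but $o(n)$ letters. By~(\ref{EqSuper}),
$\ln\Gamma(N)\geqslant(\beta+\delta-o(1))n\ln n$. This contradicts~(\ref{EqDominant}).
\end{proof}

\section{Exponential bound}\label{SectionExponential}

It remains to treat the case $\beta=1$. For a finite set of letters $S$ put
$$T_S=\frac1{|S|^3}\sum_{x,y,z\in S}(x\,y)(x\,z)
=\frac1{|S|^3}\sum_{x\in S}\Bigl(\sum_{y\in S}(x\,y)\Bigr)^2,$$
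where $(x\,x)=1$. This is a central element of $\CC\Sym(S)$ with $0\leqslant T_S\leqslant1$. If
$S\subseteq S'$, then
\begin{equation}\label{EqClose}
\|T_S-T_{S'}\|=O(1-|S|/|S'|).
\end{equation}

Let $M(\lambda)$ be the irreducible module corresponding to $\lambda\vdash n$. By the
Jucys--Murphy theory (see~\cite{OkVer}), the sum of all $3$-cycles acts on $M(\lambda)$ by the
scalar $\sum(j-i)^2-\binom n2$, where $(i,j)$ runs over the boxes of $\lambda$. Denote by
$r(\lambda)$ the greater of the lengths of the first row and the first column. Then the eigenvalue
$t(\lambda)$ of $T_N$, $|N|=n$, on $M(\lambda)$ satisfies
\begin{equation}\label{EqContent}
(r(\lambda)/n)^3-O(1/n)\leqslant t(\lambda)\leqslant3(r(\lambda)/n)^2+O(1/n).
\end{equation}
Let $t_n$ be the least eigenvalue of $T_N$ on $W(N)$.

\begin{lemma}\label{LemmaDescent}
For every large $n$ there exists $n'$ such that $\ell^{15}/2\leqslant n'\leqslant2\ell^{15}$ and
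$t_{n'}\leqslant t_n+O(1/\ell)$, where $\ell=\lceil\log_2n\rceil$.
\end{lemma}
\begin{proof}
Choose an irreducible quotient of $W(N)$ on which $T_N$ acts as $t_n$, and fix an invariant inner
product on it. Let $u$ be the tree given by Lemma~\ref{LemmaTree} for this quotient. We scale the
product so that the image of $u$ is a unit vector. Let $S_0$ be the union of all bundles.
By~(\ref{EqClose}), $\langle T_{S_0}u,u\rangle=t_n+O(1/\ell)$.

Select each bundle independently with probability $p=\ell^{15}/|S_0|$, and let $S$ be the union of
the selected bundles. Put
$$Q(S)=\sum_{x,y,z\in S}\langle(x\,y)(x\,z)u,u\rangle=|S|^3\langle T_Su,u\rangle\geqslant0.$$
A triple from three different bundles is selected with probability $p^3$. Bundles have at most
$\ell^{12}$ letters, so the other triples contribute $O(\ell^{42})$ to the expectation. Thus the
expectation of $Q(S)$ equals $\ell^{45}(t_n+O(1/\ell))$. The variance of $|S|$ is at most
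$\ell^{27}$. By Chebyshev's inequality, $\bigl||S|-\ell^{15}\bigr|\leqslant\ell^{14}$ with
probability at least $1-1/\ell$. Hence there exists $S$ of such size with
$\langle T_Su,u\rangle\leqslant t_n+O(1/\ell)$.

By Lemma~\ref{LemmaBundles}(b), $\CC\Sym(S)u$ is a subquotient of the $\Sym(S)$-module $W(S')$,
where $S'$ consists of $S$ and at most $|S|/\ell$ new letters standing for connectors. So $T_S$ has
an eigenvalue at most $t_n+O(1/\ell)$ on $W(S')$. By~(\ref{EqClose}), the same is true for
$T_{S'}$. Take $n'=|S'|$.
\end{proof}

\begin{theorem}\label{TheoremExp}
If $\beta=1$, then the sequence $c_n$ is exponentially bounded.
\end{theorem}
\begin{proof}
We have $c_n=n^{o(n)}$. By the hook formula, $\dim M(\lambda)\geqslant n!/(2r(\lambda))^n$. Hence
$r(\lambda)\geqslant n^{1-o(1)}$ for all constituents $M(\lambda)$ of $W(N)$.
By~(\ref{EqContent}), $t_k\geqslant k^{-1/20}$ for all large $k$.

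Fix a large constant $K$. Given $n\geqslant K$, apply Lemma~\ref{LemmaDescent} repeatedly until the
degree first drops to some $k<K$. Then $k\geqslant(\log_2K)^{15}/2$. Each step at least halves the
degree, and a step ending in degree $n'$ has error $O(n'^{-1/15})$. Therefore, if $K$ is large
enough,
$$t_n\geqslant t_k-O(k^{-1/15})\geqslant k^{-1/20}/2\geqslant K^{-1/20}/2.$$
By~(\ref{EqContent}), there exists $0<\delta<1/2$ such that $r(\lambda)\geqslant\delta n$ for all
large $n$ and all constituents of $W(N)$.

Fix $Y\subseteq N$ with $|Y|=\lceil\delta n\rceil$. Let $W^+$ and $W^-$ be the subspaces of $W(N)$
consisting of the elements symmetric and alternating in $Y$. By the branching rule, every
constituent meets one of them nontrivially, so they generate $W(N)$. Both are invariant under
$\Sym(Y)\times\Sym(N\setminus Y)$. Hence $c_n\leqslant2^n(\dim W^++\dim W^-)$.

The $Y$-substitutions form at most $2^n$ orbits under $\Sym(Y)$. After symmetrization or
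alternation in $Y$, substitutions from one orbit give maps that differ at most by a sign. By
Lemma~\ref{LemmaLazard}, $\dim W^\pm\leqslant2^nc_{n-|Y|}$. Thus
$c_n\leqslant2\cdot4^nc_{n-\lceil\delta n\rceil}$ for all large $n$. Iterating, we obtain
$c_n=O(8^{n/\delta})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremMain}]
Let $L$ be a non-nilpotent Lie algebra. By Theorems~\ref{TheoremLimit} and~\ref{TheoremInteger},
$c_n=(n!)^{1-\beta+o(1)}$ where $\beta=0$ or $\beta=1/q$, $q\in\mathbb N$. If $q=1$, then
Theorem~\ref{TheoremExp} gives Case 1. The other values of $\beta$ give Cases 2 and 3. By
Theorem~\ref{TheoremLimit} and the inequality $n^n\leqslant e^nn!$, for $n\geqslant m_0$ we have
$$c_n\geqslant n!\,n^{-\beta n}(\ln n)^{-C_0n}\geqslant(n!)^{1-\beta}e^{-n}(\ln n)^{-C_0n}.$$
This is the lower bound. The assertions for representations follow from~(\ref{EqRep}), after
increasing $C$ and $n_0$ if necessary.
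\end{proof}

\begin{remark}
The proof gives no explicit estimate of the term $o(1)$ in the upper bound of Case 2. It also does
not separate the higher levels of Petrogradsky's scale, all of which belong to Case 3.
\end{remark}

\section{Examples}\label{SectionExamples}

\begin{example}
Let $L$ be the free nilpotent Lie algebra of class $q\geqslant2$ and countable rank, and let $\rho$
be its left regular representation on $U(L)$. Then $c_n(\rho)=(n!)^{1-1/q}e^{O(n)}$. Thus every $q$
in Case 2 occurs (cf.~\cite{Pet97}).
\end{example}
\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem,
$$\sum_{n\geqslant0}c_n(\rho)\frac{z^n}{n!}=\exp\Bigl(z+\frac{z^2}2+\ldots+\frac{z^q}q\Bigr).$$
Substituting $z=n^{1/q}$, we get $c_n(\rho)\leqslant n!\,e^{qn}n^{-n/q}$. On the other hand,
$c_n(\rho)\geqslant(qk)!/(q^kk!)$ where $k=\lfloor n/q\rfloor$.
\end{proof}

\begin{example}
Let $L$ be the free solvable Lie algebra of derived length $3$ and countable rank.
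By~\cite{Pet97}, $c_n(L)=n!\,(\ln n)^{-n}(1+o(1))^n$. Hence Case 3 occurs for PI-algebras, and the
factor $(\ln n)^{-Cn}$ in Theorem~\ref{TheoremMain} is optimal there up to the value of $C$.
\end{example}

\begin{example}
Let $L$ be an infinite dimensional simple Lie algebra of Cartan type, e.g.\ the algebra of
polynomial vector fields in $k$ variables. Its codimensions are exponentially bounded by a theorem
of S.P.~Mishchenko; see~\cite{Mishchenko}. By the Corollary, $L$ belongs to a finitely based variety
whose codimensions are exponentially bounded.
\end{example}

\end{document}
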